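\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmM}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\uc}{\mathbb{S}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\poly}{\mathrm{Poly}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Monotonicity of core entropy]{Monotonicity of core entropy for polynomials of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{core entropy} of a polynomial with connected Julia set measures how many of its external rays land in pairs. In degree two it increases along the veins of the Mandelbrot set. We prove that it is monotone in every degree $d$: each of its sublevel sets in the connectedness locus is a polynomially convex continuum. The proof joins any polynomial $f$ with connected Julia set to $z^d$ by a continuum of polynomials, each of which has only finitely many periodic ray pairs that $f$ does not have. This is a complex counterpart of Milnor's monotonicity conjecture for real polynomials.
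\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$. We write $\poly_d$ for the space of monic centered polynomials $z^d+a_{d-2}z^{d-2}+\dots+a_0$ and identify it with $\C^{d-1}$. The polynomials with connected Julia set form the \emph{connectedness locus} $\Mc_d$. It is a continuum, and even a cellular set \cite{BH,Lav}.

The combinatorics of the Mandelbrot set $\Mc_2$ is completely understood, and one would like to know which of its features survive for $d\ge 3$. This paper deals with one of them: the dynamics becomes more complicated as the parameter moves away from the center.

\subsection{Veins of $\Mc_2$}
Let $\si$ be multiplication by $d$ on the circle of angles $\uc=\mathbb R/\mathbb Z$. A chord $\ell=\ol{ab}$ with $a\ne b$ is a \emph{leaf} of a polynomial $f$ if the external rays $R_f(a)$ and $R_f(b)$ land at the same point. Its \emph{length} $|\ell|\le\frac12$ is the distance from $a$ to $b$ in $\uc$. A chord is \emph{periodic of period $n$} if both its endpoints have exact period $n$ under $\si$.

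The pinched disk model of $\Mc_2$ \cite{Thu} is shaped like a tree rooted at the main cardioid. Each point of the model is reached from the root along a \emph{vein}. As one travels outwards along a vein, periodic leaves are gained and never lost. The reason is planar: each periodic leaf exists in a wake, which two parameter rays cut off from the root. No such separation argument is available in $\C^{d-1}$. The order that it produces, however, makes sense in any degree.

\begin{dfn}
For $f,g\in\Mc_d$, write $g\preceq f$ if all but finitely many periodic leaves of $g$ are leaves of $f$.
\end{dfn}

Clearly, the relation $\preceq$ is transitive.

\subsection{Core entropy}
Thurston defined the core entropy of a postcritically finite polynomial as the topological entropy on its Hubbard tree, and proposed it as a tool for exploring $\Mc_d$; see \cite{TBG,GT}. It can be expressed in terms of leaves, and in this form it is defined on the whole of $\Mc_d$.

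\begin{dfn}
Let $B(f)\subset\uc$ be the set of endpoints of leaves of $f\in\Mc_d$, that is, the set of biaccessible angles. The \emph{core entropy} of $f$ is
$$h(f)=\log d\cdot\dim_H B(f),$$
where $\dim_H$ is Hausdorff dimension and $\dim_H\varnothing=0$.
\end{dfn}

By a recent theorem of Gao \cite{Gao}, $h$ is a continuous extension of Thurston's core entropy. Milnor's monotonicity conjecture for real polynomials says that the level sets of entropy are connected. In the complex setting this fails already for $d=2$, because the same positive value is taken in different limbs. What monotonicity along veins gives in degree two is that the \emph{sublevel} sets
$$\Mc_d(t)=\{f\in\Mc_d\mid h(f)\le t\}$$
are connected.

\subsection{Truncations of polynomials}
Here is the idea that replaces planarity. Take a polynomial $p$ whose critical points all escape slowly, and let $\theta_i$ be the external angles of its critical values. For another polynomial $g$, consider a thin neighborhood of its filled Julia set bounded by an equipotential. Join the boundary point of angle $\theta_i$ to the conformal barycenter of this neighborhood by a hyperbolic geodesic. Slide the $i$-th critical value of $p$ down the geodesic until it has left behind a set of angles of measure $s$. The new critical values define a polynomial $\Tc_s(g)$.

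A fixed point theorem gives a continuum of solutions of the equation $\Tc_s(g)=g$, running from $p$ at $s=0$ to nearly unicritical polynomials at $s=1$. We show that, in the limit of slow escape, the solutions have essentially no periodic leaves other than those of $p$.

\subsection{Statement of the main result}
Recall that the \emph{polynomial hull} $\widehat S$ of a compact set $S\subset\C^N$ consists of the points at which $|P|\le\max_S|P|$ for all polynomials $P$. The set $S$ is \emph{polynomially convex} if $\widehat S=S$. For $N=1$ this means that $S$ is full.

\begin{thmM}
Let $d\ge 2$.
\begin{enumerate}
\item Every $f\in\Mc_d$ is joined to $z^d$ by a continuum $V\subset\Mc_d$ such that $g\preceq f$ and $h(g)\le h(f)$ for all $g\in V$.
\item For every $t\ge 0$, the set $\Mc_d(t)$ is compact, connected and polynomially convex.
\end{enumerate}
\end{thmM}

No assumption is made on $f$. It may be infinitely renormalizable or have Cremer cycles. The case $t=0$ says that the polynomials of zero core entropy form a continuum. Together with Gao's theorem, which is used nowhere else, the Main Theorem provides a substitute for veins in every degree.

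\begin{cor}\label{c:vein}
Every $f\in\Mc_d$ is joined to $z^d$ by a continuum $V\subset\Mc_d$ such that $h:V\to[0,h(f)]$ is onto and has connected fibers.
\end{cor}

We do not claim that these continua are arcs. We also leave open whether the sets $\Mc_d(t)$ are cellular, as $\Mc_d=\Mc_d(\log d)$ is.

\subsection{Previous work and organization of the paper}
Blokh, Oversteegen, Ptacek and Timorin \cite{BOPT} extended the pinched disk model to dendritic polynomials. Blokh, Oversteegen, Timorin and Wang \cite{BOTW} gave a coarser model of all of $\Mc_3$. The first of these papers was our starting point. It raises the question of how the polynomials described by laminations are assembled in $\Mc_d$.

Entropy of real polynomials with real critical points was shown to be monotone by Milnor and Thurston \cite{MT} in degree two, by Milnor and Tresser \cite{MTr} in degree three, and by Bruin and van Strien \cite{BvS} in general. For monotonicity of quadratic core entropy see \cite{Dou,Li,Tio15,Zen}, and for continuity see \cite{Tio16,DS,GT,Gao}. The closest result in higher degree is due to Luo and Park \cite{LP}: a postcritically finite polynomial has zero core entropy if and only if it lies in the main molecule. We know of no earlier result on the connectedness of $\Mc_d(t)$ for $d\ge3$ and $t<\log d$.

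Several ideas are borrowed. Truncation imitates the stunted sawtooth maps of \cite{MTr}. The map $\Tc_s$ is a relative of Thurston's pullback map and of the spider algorithm \cite{HS}. The shortest leaf of a cycle plays the role of Thurston's minor \cite{Thu}. The approximation of entropy by horseshoes in Section~\ref{s:leaves} follows the classical scheme of \cite{MS}. Lemma~\ref{l:hull} is a weak form of the description of the Shilov boundary of $\Mc_d$ by Dujardin and Favre \cite{DF}.

In Section~\ref{s:leaves} we show that core entropy respects the relation $\preceq$. Truncations are constructed in Section~\ref{s:trunc}. Section~\ref{s:proof} contains the proof of the main result.

\section{Leaves and their properties}\label{s:leaves}

Let $G_g$ be the Green function of $g\in\poly_d$, and let $G(g)$ be its largest value at a critical point. The function $G$ is continuous, proper and plurisubharmonic on $\poly_d$, and its zero set is $\Mc_d$. The inverse B\"ottcher map $\Phi_g(w)=w+O(1/w)$ is univalent for $|w|>e^{G(g)}$.

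A ray is \emph{smooth} if it continues to all positive potentials without meeting a precritical point. If $g\notin\Mc_d$, only smooth rays are used to define leaves. The \emph{cut} of a leaf is the union of its two rays and their landing point.

\subsection{Periodic leaves}
Let $f\in\Mc_d$. We use the following facts; see \cite[\S18]{Mil}. Every periodic ray lands at a repelling or parabolic point. Conversely, every such point is the landing point of finitely many rays, at least one, and these rays are periodic of the same period. If the point is parabolic of period $m$ and its multiplier has order $q$, then this \emph{ray period} equals $mq$. Let $n(f)$ be the largest ray period of a parabolic cycle of $f$, with $n(f)=0$ if there is none.

\begin{thm}[Appendix B of \cite{GM}]\label{t:stab}
Let $f\in\Mc_d$, and let a periodic ray $R_f(a)$ land at a repelling point $x$. For all $g\in\poly_d$ close to $f$, the ray $R_g(a)$ is smooth and lands at the continuation of $x$. The closed ray, parameterized by potential, depends continuously on $g$.
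\end{thm}

For a periodic chord $\ell$, let $W_\ell$ be the set of all $g\in\Mc_d$ for which $\ell$ is a leaf with a repelling landing point. By Theorem~\ref{t:stab}, it is open in $\Mc_d$.

\begin{lem}\label{l:wall}
Let $f\in\Mc_d$, and let $\ell_1,\dots,\ell_N$ be periodic chords of periods greater than $n(f)$. There is a polynomial function $P$ on $\poly_d$ such that $P(f)\ne0$ and $P$ vanishes on the boundary of each $W_{\ell_j}$ in $\Mc_d$.
\end{lem}

\begin{proof}
Let $Z_n$ be the set of polynomials having a parabolic cycle with $mq=n$. By Theorem~\ref{t:stab}, it contains the boundary of $W_\ell$ whenever $\ell$ has period $n$. Also, $f\notin Z_n$ for $n>n(f)$. So it suffices to show that $Z_n$ is algebraic. Since it is constructible, we only need to check that it is closed.

Let $g_k\to g$, and let parabolic points of $g_k$ with given $m$ and $q$ converge to $x$. If $x$ has period $m$, then $g\in Z_{mq}$. Otherwise $x$ has period $m'<m$ and a multiplier of some order $q'$. As a fixed point of $g^{m'j}$, the point $x$ is simple if $q'$ does not divide $j$, and has the same multiplicity for all multiples $j$ of $q'$. Counting the nearby fixed points of $g_k^m$, we get $m=m'q'$. Then $(g^m)'(x)=1$, so that $q=1$, and again $g\in Z_{mq}$.
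\end{proof}

\subsection{Horseshoes}
Let $f\in\Mc_d$. A \emph{sector} is a component of the complement of a cut. A \emph{strip} is the domain between two disjoint cuts. Sectors and strips are called \emph{cells}. The \emph{base} of a cell is the set of angles of the rays in its closure. It consists of one or two closed arcs, whose total length is the \emph{width} of the cell.

\begin{dfn}[Horseshoes]
An \emph{$(n,M)$-horseshoe} of $f$ consists of a strip $\Pi$ with base $J\cup J'$ and strips $\Pi_1,\dots,\Pi_M$ with bases $J_i\cup J_i'$, such that:
\begin{enumerate}
\item the closures $\ol\Pi_i$ are pairwise disjoint and lie in $\Pi$;
\item $f^n$ maps each $\ol\Pi_i$ homeomorphically onto $\ol\Pi$;
\item $J_i\subset J$ and $J_i'\subset J'$, while $\si^n(J_i)=J$ and $\si^n(J_i')=J'$.
\end{enumerate}
\end{dfn}

Every sequence $(i_0,i_1,\dots)$ with terms in $\{1,\dots,M\}$ determines angles $a$, $b$ with $\si^{nj}(a)\in J_{i_j}$ and $\si^{nj}(b)\in J'_{i_j}$ for all $j$. We call the sequence the \emph{code} of $\ol{ab}$.

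\begin{lem}\label{l:horse}
All these chords are leaves of $f$, and $h(f)\ge\frac1n\log M$.
\end{lem}

\begin{proof}
The inverse branches $\psi_i:\Pi\to\Pi_i$ map the Jordan domain $D=\Pi\cap\{G_f<1\}$ into a compact subset of $D$. Hence the nested domains $\psi_{i_0}\circ\dots\circ\psi_{i_j}(D)$ shrink to a point. Each of them contains tails of both $R_f(a)$ and $R_f(b)$, so both rays land at this point. The angles $a$ form a self-similar set with $M$ disjoint pieces of ratio $d^{-n}$, which has dimension $\log M/(n\log d)$.
\end{proof}

\begin{prop}\label{p:horse}
If $h(f)>t\ge0$, then $f$ has an $(n,M)$-horseshoe with $M-4>e^{tn}$.
\end{prop}

\begin{proof}
Fix $t'$ with $t<t'<h(f)$. Only countably many points are landing points of three or more rays. The angles of the rays landing at a given point form a set of zero capacity, hence of dimension zero. (These are theorems of Moore and Beurling; see \cite[Chapters 2 and 9]{Pom}.)

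Call a leaf \emph{regular} if the grand orbit of its landing point contains neither a critical point nor a landing point of three rays. The endpoints of regular leaves form a set of the same dimension as $B(f)$. Distinct regular leaves have disjoint cuts. Images and pullbacks of regular leaves are regular.

In this proof all leaves are regular and all cells are bounded by regular leaves. If a cell contains no critical value, then each component of the preimage of its closure is the closure of a cell. This cell is $d$ times narrower and is mapped homeomorphically.

\smallskip\noindent\emph{Narrow cells containing critical values.}
Let $E_k$ be the union of the bases of all cells of width at most $\eps=d^{-k}$ that contain a critical value. We claim that $E_k$ meets at most $14d$ of the half-open $d$-adic intervals of length $d^{-k}$.

Consider such cells containing a given critical value. If two of them are distinct, then a bounding cut of one lies in the other. In particular, their bases meet. If each of these cells has a bounding leaf of length at most $\eps$, then all the bases have diameter at most $2\eps$ and lie in one arc of length $6\eps$.

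Otherwise some cell $\Pi$ has no such bounding leaf. Let $\Pi^*$ be another of our cells. Either a bounding cut of $\Pi^*$ lies in $\Pi$, or a bounding cut of $\Pi$ lies in $\Pi^*$. In the latter case the corresponding leaf, being longer than $\eps$, has an endpoint in each base arc of $\Pi^*$. In both cases each base arc of $\Pi^*$ meets the base of $\Pi$. So all the bases lie in two arcs of length $3\eps$. The claim follows.

\smallskip\noindent\emph{Good times.}
Choose $K\ge2$ so large that $14d\sum_{k\ge K}e^{-t'k}\le1$. For a leaf $\ol{ab}$ with ordered endpoints, set $a_j=\si^j(a)$ and $b_j=\si^j(b)$. Call $n$ a \emph{bad time} if $a_j\in E_{K+n-j}$ for some $0\le j\le n$, and a \emph{good time} otherwise.

If $n$ is bad, then the first $n+K$ digits of $a$ in base $d$ end with a block of some length $k\ge K$, and for each $k$ there are at most $14d$ possible blocks. Consider the angles $a$ for which all $n\ge n_1$ are bad. Let $c_m$ count their initial words of length $m$. Then
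$$c_m\le 14d\sum_{K\le k\le m}c_{m-k}\qquad(m\ge n_1+K),$$
whence $c_m=O(e^{t'm})$. Thus the angles with finitely many good times form a set of dimension at most $t'/\log d$.

Suppose that $n$ is good. Then any cell of width at most $d^{-K}$ whose closure contains the cut of $\ol{a_nb_n}$ pulls back univalently along the orbit, down to time $0$. Indeed, its pullback at time $j$ has width at most $d^{-(K+n-j)}$ and has $a_j$ in its base, so it contains no critical value.

In particular, if $|\ol{a_nb_n}|\le d^{-K}$, we can pull back the narrow sector bounded by this leaf and obtain $|\ol{ab}|\le d^{-K-n}$. Therefore $|\ol{a_nb_n}|>d^{-K}$ at all sufficiently large good times.

\smallskip\noindent\emph{Returns.}
Good times of a leaf give good times of its iterates. Hence there are $d$-adic intervals $I$, $I'$ of length $d^{-K-2}$, with disjoint closures, that have the following property. The angles $a$ such that $(a,b)\in I\times I'$, and $(a_n,b_n)\in I\times I'$ for infinitely many good $n$, form a set of dimension greater than $t'/\log d$.

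Let $M_n$ count the initial words of length $n$ of the angles $a$ for which $n$ is good and both $(a,b)$ and $(a_n,b_n)$ lie in $I\times I'$. For every $n_1$, the corresponding $d$-adic intervals with $n\ge n_1$ cover the set just described. It follows that $\sum M_ne^{-t'n}=\infty$. So we can fix $n$ with $M_n-6>e^{tn}$.

Choose one leaf for each of the $M_n$ words. These leaves and their $\si^n$-images join $I$ to $I'$ and do not cross. Let $\Pi$ be the strip between the two extreme ones. Its width is less than $d^{-K}$, so $\ol\Pi$ pulls back univalently along each of the $M_n$ orbits.

One base arc of the pullback is mapped by $\si^n$ into $I$, and it determines the word. Thus the $M_n$ pullbacks are distinct components of $f^{-n}(\ol\Pi)$, and each of them meets $\ol\Pi$. Each bounding cut of $\Pi$ meets at most one of them. At least $M_n-2$ pullbacks therefore lie in $\Pi$, and they form the required horseshoe.
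\end{proof}

\begin{thm}[Entropy is forced by periodic leaves]\label{t:force}
Let $g\in\Mc_d$ and $h(g)>t\ge0$. For every $n_0$, there is a finite set of periodic leaves of $g$, all of periods greater than $n_0$, such that $h(f)>t$ for every $f\in\Mc_d$ having all these leaves.
\end{thm}

\begin{proof}
Take the horseshoe of $g$ given by Proposition~\ref{p:horse}, and number the arcs $J_i$ in their order in $J$. Choose leaves of $g$ with periodic codes as follows. The codes of $\ell^-$ and $\ell^+$ begin with $2$ and $M-1$, respectively. For $2<i<M-1$, the code of $\ell_i^-$ begins with $(i,1)$, and the code of $\ell_i^+$ begins with $(i,M)$. We can arrange that all these leaves have different periods, greater than $n_0$.

Suppose that they are leaves of $f$. Leaves of different periods have disjoint cuts. In the plane of $f$, let $\Pi$ be the strip between $\ell^\pm$, let $S_i$ be the strip between $\ell_i^\pm$, and let $S_i'$ be the strip between $\si^n(\ell_i^\pm)$. By the choice of codes, the closures $\ol S_i$ are disjoint and lie in $\Pi$, while $\ol\Pi\subset S_i'$.

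The map $\si^n$ takes the base of $S_i$ bijectively onto that of $S_i'$. Hence, for every $R>0$, the map $f^n$ is injective on the Jordan curve bounding $S_i\cap\{G_f<R\}$. By the argument principle, $f^n$ maps $\ol S_i$ homeomorphically onto $\ol{S_i'}$. The preimages of $\Pi$ in the strips $S_i$ form an $(n,M-4)$-horseshoe of $f$. It remains to apply Lemma~\ref{l:horse}.
\end{proof}

\begin{cor}\label{c:order}
If $g\preceq f$, then $h(g)\le h(f)$.
\end{cor}

\begin{proof}
Otherwise apply Theorem~\ref{t:force} with $t=h(f)$, taking $n_0$ greater than the periods of the periodic leaves of $g$ that are not leaves of $f$.
\end{proof}

In particular, $h$ is constant on the fibers of the model of \cite{BOPT}.

\section{Truncations of polynomials}\label{s:trunc}

\subsection{Level polynomials}
Let $Q\in\poly_d$ have $d-1$ distinct critical values. A \emph{leg} of $Q$ is a simple curve that starts at a critical value, avoids the other critical values, and tends to infinity in some direction $\theta\in\uc$. The $d$ lifts of the leg tend to infinity in the directions from $\si^{-1}(\theta)$. Exactly two of them meet, at a critical point. Their directions are the endpoints of the \emph{critical chord of the leg}. This chord does not change when $Q$ and the leg are deformed continuously with $\theta$ fixed.

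\begin{dfn}[Level polynomials]
Let $0<r<\frac12$. Call $p\in\poly_d$ a \emph{level polynomial of level $r$} if $G_p=r$ at all critical points of $p$, and the critical values have $d-1$ distinct irrational external angles $\theta_1,\dots,\theta_{d-1}$. The segments of external rays from the critical values to infinity are legs of $p$. Their critical chords $\kappa_1,\dots,\kappa_{d-1}$ form the \emph{critical portrait} of $p$.
\end{dfn}

\begin{thm}[\cite{Gol}; Section 3 of \cite{Kiw}]\label{t:uniq}
Two level polynomials with the same level and the same critical portrait are equal.
\end{thm}

The next lemma is also well known.

\begin{lem}\label{l:itin}
If $\ell$ is a periodic chord and no iterate of $\ell$ crosses a chord $\kappa_i$, then $\ell$ is a leaf of $p$.
\end{lem}

\begin{proof}
Since the angles $\theta_i$ are irrational, the periodic rays of $p$ are smooth and land. The $d-1$ curves formed by the pairs of meeting lifts of the legs cut the plane into $d$ domains. The disk $D=\{G_p<dr\}$ contains no critical values. Its preimage consists of $d$ disks, relatively compact in $D$, one in each domain. So a point of the Julia set is determined by its itinerary with respect to these domains. The landing points of the two rays of $\ell$ have the same itinerary.
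\end{proof}

\subsection{The maps $\Tc_s$}
Fix a level polynomial $p$ of level $r$. For any $g\in\poly_d$, set
$$\rho(g)=G(g)+(d-1)r,\qquad \Omega_g=\{z\mid G_g(z)<\rho(g)\}.$$
Then $\Omega_g$ is a Jordan domain, and $\gamma_g(\theta)=\Phi_g(e^{\rho(g)+2\pi i\theta})$ parameterizes its boundary.

By the theory of conformal barycenters \cite{DE}, there is a conformal map $\chi_g:\disk\to\Omega_g$, unique up to a rotation of $\disk$, such that the boundary correspondence $\zeta_g=\chi_g^{-1}\circ\gamma_g$ satisfies
\begin{equation}\label{e:bary}
\int_{\uc}\zeta_g(\theta)\,d\theta=0.
\end{equation}
Nothing below depends on the rotation. We call $\chi_g(0)$ the \emph{center} of $\Omega_g$. Let $\omega_g$ be the image of Lebesgue measure under $\zeta_g$. It is a probability measure on $\partial\disk$ with full support and no atoms.

The barycenter depends continuously on the measure. Riemann maps of uniformly convergent Jordan curves converge uniformly on $\ol\disk$, by Rad\'o's theorem \cite[Chapter 2]{Pom}. Thus all these objects depend continuously on $g$.

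\begin{dfn}[Shadows]
Let $|\zeta|=1$ and $0<u<1$. The \emph{shadow} of the point $u\zeta$ is the closed arc of $\partial\disk$ around $\zeta$ cut off by the hyperbolic geodesic through $u\zeta$ perpendicular to the radius. The shadow of $\zeta$ is $\{\zeta\}$.
\end{dfn}

The $\omega_g$-measure of the shadow of $u\zeta_g(\theta_i)$ is continuous in $(g,u)$. It is strictly decreasing in $u$ and vanishes at $u=1$. For $s\in[0,1]$, let $u_i(g,s)$ be the least $u\in[r,1]$ for which this measure is at most $s$. The function $u_i$ is continuous, with $u_i(g,0)=1$ and $u_i(g,1)=r$. Set
$$w_i(g,s)=\chi_g\big(u_i(g,s)\,\zeta_g(\theta_i)\big).$$
Let $\Lambda_i(g,s)$ be the curve that goes from $w_i(g,s)$ to $\gamma_g(\theta_i)$ along the hyperbolic geodesic of $\Omega_g$, and then to infinity along $R_g(\theta_i)$. These $d-1$ curves are pairwise disjoint. The points $w_i(p,0)$ are the critical values of $p$.

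Consider the map that sends a polynomial in $\poly_d$ with $d-1$ distinct critical values to the set of these values. It is a covering of the space of $(d-1)$-point subsets of $\C$; see \cite{Loo}. Since $[0,1]\times\poly_d$ is simply connected, the following definition makes sense.

\begin{dfn}[Truncation maps]
Let $(s,g)\mapsto\Tc_s(g)\in\poly_d$ be the unique continuous map such that $\Tc_0(p)=p$ and the critical values of $\Tc_s(g)$ are the points $w_i(g,s)$. A polynomial $g$ with $\Tc_s(g)=g$ is called an \emph{$s$-truncation} of $p$.
\end{dfn}

The curve $\Lambda_i(g,s)$ is a leg of $\Tc_s(g)$. By continuity, its critical chord is $\kappa_i$ for all $g$ and $s$.

\begin{thm}[Browder \cite{Bro}]\label{t:brow}
Let $\mathcal B$ be a nonempty compact convex subset of a Euclidean space, and let $T:[0,1]\times \mathcal B\to \mathcal B$ be continuous. Then the set $\{(s,x)\mid T(s,x)=x\}$ contains a continuum that meets both $\{0\}\times \mathcal B$ and $\{1\}\times \mathcal B$.
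\end{thm}

\begin{prop}\label{p:cont}
There is a continuum $\mathcal C\subset[0,1]\times\{G\le r\}$ that contains $(0,p)$, contains a point with $s=1$, and consists of pairs $(s,g)$ in which $g$ is an $s$-truncation of $p$.
\end{prop}

\begin{proof}
Set $\|g\|=\max_j|a_j|^{1/(d-j)}$, where the $a_j$ are the non-leading coefficients of $g$. Below, $C$ denotes constants depending only on $d$.

The critical points of $g$ have modulus at most $C\|g\|$, and it follows that $e^{G(g)}\le C(1+\|g\|)$. Since $\Phi_g(w)=w+O(1/w)$ is univalent, $\ol\Omega_g$ lies in the disk of radius $2e^{\rho(g)}$ about $0$. The only polynomial in $\poly_d$ with all critical values equal to $0$ is $z^d$. Hence, by homogeneity, $\|Q\|^d$ is at most $C$ times the largest modulus of a critical value of $Q$. Combining these bounds, we get
$$\|\Tc_s(g)\|^d\le C(1+\|g\|).$$
So for large $R$ all the maps $\Tc_s$ send the polydisk $\{\|g\|\le R\}$ into itself, and Theorem~\ref{t:brow} applies.

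If $\Tc_s(g)=g$, then the critical values of $g$ lie in $\ol\Omega_g$. Thus $dG(g)\le\rho(g)$, that is, $G(g)\le r$. If moreover $s=0$, then all the critical values lie on $\partial\Omega_g$, and the legs are segments of external rays of $g$. In this case $g$ is a level polynomial of level $r$ with critical portrait $\{\kappa_i\}$. By Theorem~\ref{t:uniq}, $g=p$.
\end{proof}

\section{Proof of the main result}\label{s:proof}

Let $\Xc$ be the set of all limits of sequences of level polynomials whose levels tend to zero. It is a compact subset of $\Mc_d$. We first treat polynomials in $\Xc$, and then reduce the general case to this one.

\subsection{Limits of truncations}
The following lemma is the main step of the proof.

\begin{lem}\label{l:key}
Every $f\in\Xc$ is joined to $z^d$ by a continuum in $\Mc_d$ that consists of polynomials $g\preceq f$.
\end{lem}

We prepare for its proof with two propositions, in which the following is assumed. The $p_k$ are level polynomials of levels $r_k\to0$, and $g_k$ is an $s_k$-truncation of $p_k$. We write $\Omega_k$, $\chi_k$, $\omega_k$ for the objects associated with $g_k$ and $p_k$. The \emph{legs} are the curves $\Lambda_i(g_k,s_k)$. The polynomials $g_k$ converge to some $g\in\Mc_d$, and the centers $o_k$ of $\Omega_k$ converge to a point $o$.

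Call a periodic leaf of $g$ \emph{admissible} if it lands on a repelling cycle that contains neither $o$ nor a critical value of $g$. All but finitely many periodic leaves of $g$ are admissible.

Let $\ell=\ol{ab}$ be admissible, and let $\ell'$ be the leaf in the orbit of $\ell$ with $\si(\ell')=\ell$. Form a curve $\Gamma_k(\ell)$ from the parts of $R_{g_k}(a)$ and $R_{g_k}(b)$ outside $\Omega_k$, together with the hyperbolic geodesic of $\Omega_k$ joining their endpoints. The side of this curve that does not contain $o_k$ is called the \emph{far side}.

\begin{prop}\label{p:neck}
The following statements hold for all large $k$.
\begin{enumerate}
\item The curve $\Gamma_k(\ell)$ avoids $o_k$ and the critical values of $g_k$. One of its lifts under $g_k$ tends to infinity in the directions of the endpoints of $\ell'$.
\item The far side spans an arc of directions of length $|\ell|$.
\item If a leg meets $\Gamma_k(\ell)$, then $|\ell|\le s_k$.
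\item If the far side contains a critical value of $g_k$, then $s_k<|\ell|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x$ be the landing point of $\ell$ for $g$. By Theorem~\ref{t:stab}, $\ell$ and $\ell'$ are leaves of $g_k$. The equipotential $\partial\Omega_k$ has level at most $dr_k\to0$. Hence the part of the cut of $\ell$ inside $\Omega_k$ is a crosscut that shrinks to $x$ as $k\to\infty$.

By the Gehring--Hayman theorem \cite[Theorem 4.20]{Pom}, the diameter of the geodesic $C_k$ with the same endpoints is at most an absolute constant times that of the crosscut. So $C_k$ also shrinks to $x$. Thus $\Gamma_k(\ell)$ differs from the cut of $\ell$ only in a small disk about $x$, and this disk contains neither $o_k$ nor a critical value. The cut of $\ell'$ is a lift of the cut of $\ell$, and (1) follows.

Points of $C_k$ are uniformly close to $\partial\Omega_k$. By Koebe's distortion theorem, any hyperbolic neighborhood of $C_k$ of fixed radius shrinks to $x$. Therefore the hyperbolic distance from $C_k$ to $o_k$ tends to infinity, and so does the distance from $C_k$ to the critical values lying in $\Omega_k$.

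Pass to the unit disk by $\chi_k^{-1}$. Let $\Delta$ be the hyperbolic half-plane bounded by $C_k$ and not containing $0$, and let $J$ be its arc on $\partial\disk$. The Euclidean length of $J$ tends to zero, so \eqref{e:bary} gives $\omega_k(J)\le\frac12+o(1)$. Since $\omega_k(J)$ equals either $|\ell|$ or $1-|\ell|$, we get $\omega_k(J)=|\ell|$ for large $k$. This is (2).

If $s_k=0$, then (4) is trivial. So is (3), because the legs are then segments of irrational rays outside $\Omega_k$. Assume that $s_k>0$, and let $w=u\zeta$ with $|\zeta|=1$ represent a critical value. Since $w$ is far from $C_k$, the half-plane bounded by $C_k$ and not containing $w$ is seen from $w$ under an angle less than $\pi/2$. Note that the shadow of $w$ consists of the points of $\partial\disk$ seen from $w$ within the angle $\pi/2$ of the direction to $\zeta$.

If the leg starting at $w$ meets $\Gamma_k(\ell)$, then the segment $[w,\zeta]$ meets $C_k$. Hence $w\notin\Delta$ and $\zeta\in J$, and so $J$ lies in the shadow of $w$. The shadow has measure at most $s_k$, which proves (3).

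If $w\in\Delta$, then the half-plane opposite to $\Delta$ contains $0$, and the direction from $w$ to $0$ is opposite to the direction to $\zeta$. Hence the shadow of $w$ lies in the interior of $J$ and has measure less than $|\ell|$. Moreover, $u>r_k$, since $0$ is far from $\Delta$. By the definition of $u$, the shadow has measure exactly $s_k$. This proves (4).
\end{proof}

\begin{prop}\label{p:leaf}
Let $\ell$ be admissible. For all large $k$, we have $s_k<|\ell|$, and $\ell$ is a leaf of $p_k$.
\end{prop}

\begin{proof}
All leaves in the orbit of $\ell$ are admissible. Take $k$ so large that Proposition~\ref{p:neck} holds for each of them, and let $m$ be a shortest one.

Suppose that the far side of $\Gamma_k(m)$ contains no critical value. Then each lift of $\Gamma_k(m)$ bounds a univalent pullback of this side, which spans an arc of directions of length $|m|/d$. By (1), the leaf preceding $m$ in the orbit has length $|m|/d$, a contradiction. So the far side contains a critical value, and $s_k<|m|$ by (4).

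Thus all leaves of the orbit are longer than $s_k$. By (3), the legs are disjoint from the curves $\Gamma_k$ of all these leaves. Hence the lifts of the legs are disjoint from the lifts of these curves.

The two meeting lifts of the $i$-th leg form a curve whose directions at infinity are the endpoints of the critical chord $\kappa_i$ of $p_k$. By (1), the endpoints of each leaf of the orbit are the directions of a lift of some $\Gamma_k$. Disjoint curves cannot have alternating directions at infinity. So no leaf of the orbit crosses a chord $\kappa_i$, and Lemma~\ref{l:itin} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:key}]
Choose level polynomials $p_k\to f$ with $r_k\to0$, and let $\mathcal C_k$ be the continua given by Proposition~\ref{p:cont}. Passing to a subsequence, we may assume that they converge in the Hausdorff metric. The projection $V$ of the limit to $\poly_d$ is a continuum in $\Mc_d$ containing $f$.

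Every $g\in V$ is a limit of truncations $g_k$ of $p_k$, and along a further subsequence the centers converge. By Proposition~\ref{p:leaf}, an admissible leaf $\ell$ of $g$ is a leaf of infinitely many $p_k$. If its period is greater than $n(f)$, then the corresponding rays of $f$ land at repelling points. By Theorem~\ref{t:stab}, these points coincide. Hence $g\preceq f$.

Now take $g_k$ with $s_k=1$, and let $g\in V$ be a limit of such polynomials, with limit center $o$. The critical values of $g_k$ are images under $\chi_k$ of points of modulus $r_k$, so they all converge to $o$. Thus $g$ has only one critical value, and $g(z)=z^d+o$. The point $o$ is not a repelling periodic point, because its only preimage is critical. So every periodic leaf of $g$ with a repelling landing point is admissible. By Proposition~\ref{p:leaf}, it would have length greater than $1$. Therefore $g$ has no such leaves.

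It follows that $g$ has a non-repelling fixed point. Otherwise it would have $d$ distinct repelling fixed points. As there are only $d-1$ fixed rays, one of these points would be the landing point of a cycle of at least two rays. Thus $g$ belongs to
$$H=\{z^d+x-x^d\mid |dx^{d-1}|\le1\}.$$
This is a continuum in $\Mc_d$ containing $z^d$. If $|dx^{d-1}|<1$, the Julia set is a Jordan curve and there are no leaves. By Theorem~\ref{t:stab}, no polynomial in $H$ has a periodic leaf with a repelling landing point. So each of them has finitely many periodic leaves, and $V\cup H$ is the required continuum.
\end{proof}

\subsection{The maximum principle}

\begin{lem}\label{l:hull}
The polynomial hull of $\Xc$ is $\Mc_d$.
\end{lem}

\begin{proof}
The set $\Mc_d$ is polynomially convex, being the zero set of the nonnegative continuous plurisubharmonic function $G$. So $\widehat\Xc\subset\Mc_d$.

For the opposite inclusion, let $P$ be a polynomial function on $\poly_d$, and let $0<r<\frac12$. We work in the space of polynomials with marked critical points $c_1,\dots,c_{d-1}$, which is also a copy of $\C^{d-1}$. Among the points of $\{G\le r\}$ where $|P|$ is maximal, choose a point $g_0$ farthest from the origin. For each $j$ with $G_{g_0}(c_j)=r$, the function $\varphi_j(g)=\Phi_g^{-1}(g(c_j))$ is holomorphic near $g_0$.

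Near $g_0$, the analytic set on which all these functions keep their values lies in $\{G\le r\}$. Suppose that it contains a nonconstant holomorphic disk centered at $g_0$. By the maximum principle, $|P|$ is constant on this disk, which contradicts the choice of $g_0$. So the analytic set has dimension zero at $g_0$.

Hence all $d-1$ critical points of $g_0$ have potential $r$, and the map $(\varphi_1,\dots,\varphi_{d-1})$ is open at $g_0$. In particular, $g_0$ is a limit of level polynomials of level $r$. Letting $r\to0$, we get $\max_{\Mc_d}|P|\le\max_\Xc|P|$.
\end{proof}

We use the local maximum modulus principle in the following form.

\begin{thm}[Rossi \cite{Ros}]\label{t:rossi}
Let $S\subset\C^N$ be compact, and let $Y\subset\widehat S\sm S$ be open in $\widehat S$. If a polynomial vanishes on the boundary of $Y$ in $\widehat S$, then it vanishes on $Y$.
\end{thm}

\begin{prop}\label{p:reach}
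Every $f\in\Mc_d$ is joined to a point of $\Xc$ by a continuum in $\Mc_d$ that consists of polynomials $g\preceq f$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of periodic chords that have period greater than $n(f)$ and are not leaves of $f$. Set
$$A=\Mc_d\sm\bigcup_{\ell\in\mathcal F}W_\ell.$$
This set is compact and contains $f$. Every $g\in A$ satisfies $g\preceq f$, since only finitely many leaves of $g$ land at parabolic points.

Suppose that the component of $f$ in $A$ misses $\Xc$. Then $f$ lies in a closed and open subset of $A$ that misses $\Xc$. A small neighborhood $O$ of this subset in $\poly_d$ is disjoint from $\Xc$, and its boundary is disjoint from $A$. The compact set $\partial O\cap\Mc_d$ is covered by finitely many sets $W_{\ell_1},\dots,W_{\ell_N}$ with $\ell_j\in\mathcal F$.

Take $P$ from Lemma~\ref{l:wall}, and set
$$Y=\{g\in\Mc_d\cap O\mid P(g)\ne0\}\sm(W_{\ell_1}\cup\dots\cup W_{\ell_N}).$$
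The set $Y$ is open in $\Mc_d$, since $P$ vanishes on the boundaries of the $W_{\ell_j}$. A point of $\ol Y$ where $P\ne0$ lies in no $W_{\ell_j}$. Such a point is therefore not on $\partial O$, and it belongs to $Y$. So $P$ vanishes on the boundary of $Y$ in $\Mc_d=\widehat\Xc$. By Theorem~\ref{t:rossi}, $P$ vanishes on $Y$. But $f\in Y$ and $P(f)\ne0$, a contradiction.
\end{proof}

\subsection{Sublevel sets of core entropy}

\begin{proof}[Proof of the Main Theorem]
(1) By Proposition~\ref{p:reach}, $f$ is joined to some $f'\in\Xc$ by a continuum of polynomials $g\preceq f$. By Lemma~\ref{l:key}, $f'$ is joined to $z^d$ by a continuum of polynomials $g\preceq f'\preceq f$. Let $V$ be the union of these two continua. By Corollary~\ref{c:order}, $h\le h(f)$ on $V$.

(2) By (1), every point of $\Mc_d(t)$ is joined to $z^d$ by a continuum in $\Mc_d(t)$. So this set is connected.

Let $g\in\Mc_d$ and $h(g)>t$. Apply Theorem~\ref{t:force} with $n_0=n(g)$ to get leaves $\ell_1,\dots,\ell_N$. The set $W=W_{\ell_1}\cap\dots\cap W_{\ell_N}$ is a neighborhood of $g$ in $\Mc_d$ disjoint from $\Mc_d(t)$. Hence $\Mc_d(t)$ is compact.

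Let $S$ be the polynomial hull of $\Mc_d(t)$. It lies in $\Mc_d$. The polynomial $P$ given by Lemma~\ref{l:wall} for $g$ and $\ell_1,\dots,\ell_N$ vanishes on the boundary of $S\cap W$ in $S$. By Theorem~\ref{t:rossi}, it vanishes on $S\cap W$. Since $P(g)\ne0$, we conclude that $g\notin S$. Thus $S=\Mc_d(t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:vein}]
By \cite[Theorem 1.1]{Gao}, $h$ is continuous on $\Mc_d$. If $h(f)=0$, take $V=\Mc_d(0)$. Otherwise fix $N$, and set $t_j=(1-j/N)h(f)$ and $f_0=f$.

Suppose that $f_j$ with $h(f_j)=t_j$ has been chosen and that $j<N$. Let $V_j$ be the component of $f_j$ in $\{t_{j+1}\le h\le t_j\}$. Since $\Mc_d(t_j)$ is a continuum containing $z^d$, the boundary bumping theorem shows that $V_j$ contains a point $f_{j+1}$ with $h(f_{j+1})=t_{j+1}$. Finally, put $V_N=\Mc_d(0)$. Let $V$ be a Hausdorff limit of the continua $V_0\cup\dots\cup V_N$ along a sequence $N\to\infty$. It contains $f$ and $z^d$, and $h(V)=[0,h(f)]$.

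Given $t\in[0,h(f)]$ and $\delta>0$, the union of those $V_j$ that meet $\{|h-t|\le\delta\}$ is connected. A limit of these unions is a continuum that contains $V\cap\{|h-t|<\delta\}$ and lies in $V\cap\{|h-t|\le\delta\}$. As $\delta$ decreases to $0$, these continua are nested, and their intersection is $V\cap h^{-1}(t)$. So this fiber is connected.
\end{proof}

\end{document}
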